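\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\e}{\varepsilon}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\numberwithin{equation}{section}

\begin{document}

\title[Curvature lowers the Carleson exponent]{Curvature lowers the critical exponent in Carleson's problem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carleson's problem asks how much Sobolev regularity forces a solution of the Schr\"odinger equation to converge almost everywhere to its initial data. On $\R^n$ the critical exponent is $\frac{n}{2(n+1)}$. We prove that curvature lowers it. For every $n\ge2$ there is $\e_n>0$ such that, on all Damek-Ricci spaces and all symmetric spaces of noncompact type of dimension $n$, convergence holds for arbitrary data in $H^\beta$ with
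\[
\beta>\frac{n}{2(n+1)}-\e_n\,,
\]
even along general $\frac12$-H\"older curves. The same is true on every complete, simply connected, analytic manifold which has the local smoothing property and does not split off a line.

\medskip

We also show that convergence fails for $\beta<\frac{n}{3(n+1)}$. So for $n\ge4$, the threshold on a Damek-Ricci space lies strictly between the radial one and the Euclidean one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $M$ be a complete connected Riemannian manifold of dimension $n$, and let $S_tf=e^{-it\Delta}f$ be the solution of
\[
\begin{cases}
i\frac{\partial u}{\partial t}=\Delta u\,, & (x,t)\in M\times\R\,,\\
u(\cdot,0)=f\,, & \text{on } M\,.
\end{cases}
\]
Carleson's problem is to find the infimum $\beta(M)$ of those $\beta$ for which
\[
\lim_{t\to0}S_tf(x)=f(x)\quad\text{almost everywhere}
\]
whenever $f\in H^\beta(M)=(1-\Delta)^{-\beta/2}L^2(M)$. The Euclidean answer is $\beta(\R^n)=\frac n{2(n+1)}$. It is due to Carleson \cite{C} and Dahlberg-Kenig \cite{DK} for $n=1$, and to Bourgain \cite{B2}, Du-Guth-Li \cite{DGL} and Du-Zhang \cite{DZ} for $n\ge2$. The endpoint is treated in the recent preprints \cite{O}. On the standard torus of dimension $n\ge2$ the exponent is larger, namely $\frac n{n+2}$ \cite{CGZ,GT}.

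On Damek-Ricci spaces, among which we count the real hyperbolic spaces $\mathbb H^n$, the problem is understood for radial data. Dewan \cite{D1} and Dewan-Ray \cite{DR} found the threshold $1/4$, and Dewan \cite{D2} showed that it does not change when vertical lines are replaced by general curves. For data without symmetry, Cowling \cite{Cow} obtained the sufficient condition $\beta>1$ in an abstract setting, Wang-Zhang \cite{WZ} obtained $\beta>1/2$ on $\mathbb H^n$, and Dewan \cite{D3} obtained $\beta\ge1/2$ on $\mathbb H^2$. See \cite{D4} for a recent account.

There are thus two natural candidates for the exponent of a Damek-Ricci space: the radial one and the Euclidean one. For $n\ge4$, the first is ruled out by placing Bourgain's example in a small ball.

\begin{theorem}\label{counter}
Let $n\ge2$ and $0\le\beta<\frac n{3(n+1)}$. There exist $f\in H^\beta(M)$ and $t_j\downarrow0$ such that $\sup_j|S_{t_j}f|=\infty$ on a set of positive measure.
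\end{theorem}

Our main result rules out the second candidate in every dimension. It uses no group structure, and we need three definitions to state it.

We say that $f$ has \emph{frequency} $R\ge1$ if its spectrum with respect to $\sqrt{-\Delta}$ lies in $[R/2,2R]$. The manifold has the \emph{local smoothing property} if, for all $\chi\in C_c^\infty(M)$, $\e>0$ and all such $f$,
\begin{equation}\label{LS}
\int_{-1}^1\|\chi S_tf\|_2^2\,dt\le C_{\chi,\e}\,R^{-1+\e}\|f\|_2^2\,.
\end{equation}

Let $\mathcal R$ be the curvature tensor. We call $x\in M$ a \emph{curved point} if no non-zero vector of $T_xM$ is annihilated by all the endomorphisms $(\nabla^j\mathcal R)(X_1,\dots,X_{j+2})$, $0\le j\le n$. This is an open condition. It holds wherever the Ricci tensor is non-degenerate.

Finally, in the spirit of \cite{CLV,D2}, we call a continuous family of curves $\gamma_x(t)$ with $\gamma_x(0)=x$ \emph{admissible} if every point of $M\times\{0\}$ has a neighborhood on which
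\begin{align*}
(\mathscr H_1)\qquad&\dist(\gamma_x(t),\gamma_x(t'))\le C|t-t'|^{1/2}\,,\\
(\mathscr H_2)\qquad&\dist(x,x')\le C\dist(\gamma_x(t),\gamma_{x'}(t))\,.
\end{align*}
The vertical lines $\gamma_x(t)=x$ are admissible.

\begin{theorem}\label{main}
For every $n\ge2$ there is $\e_n>0$, depending only on $n$, with the following property. Let $M$ have the local smoothing property, let $\gamma$ be admissible and let $\beta>\frac n{2(n+1)}-\e_n$. Then every curved point has a neighborhood $U$ such that, for some $t_0>0$ and all $f\in H^\beta(M)$,
\[
\Big\|\sup_{|t|\le t_0}|S_tf(\gamma_x(t))|\Big\|_{L^2(U)}\le C\|f\|_{H^\beta(M)}\,.
\]
\end{theorem}

Here $S_tf(\gamma_x(t))$ is defined by its Littlewood-Paley series. The proof shows that this series converges uniformly in $|t|\le t_0$ for almost every $x\in U$.

The proof starts from the broad-narrow iteration of Du-Zhang \cite{DZ}, which builds on \cite{BG}, carried out with variable coefficients. That iteration can be sharp in two different ways, and we have to exclude both.
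\begin{itemize}
\item The waves may meet transversally at large angles. Then the multilinear Kakeya inequality is nearly an equality on an $n$-dimensional subset of $\R^{n+1}$, with many directions through each point. We show, by an entropy argument and Bourgain's projection theorem, that this is impossible.
\item The waves may run inside the set on which the solution is large. We show that this set is then close to a few graphs $t=h(x)$. A geodesic running along such a graph has velocity in $\{dh(v)=1,\ \Hess h(v,v)=0\}$. In Bourgain's example $h$ is affine, and this set is a hyperplane. Curvature prevents $\Hess h$ from vanishing, so the velocities are confined to codimension two, where decoupling is stronger.
\end{itemize}

\begin{corollary}\label{cor}
Let $M$ be one of the following manifolds, of dimension $n\ge2$:
\begin{enumerate}
\item a Damek-Ricci space;
\item a Riemannian symmetric space of noncompact type, of any rank;
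\item a complete, simply connected, real analytic manifold with the local smoothing property which is not a Riemannian product $\R\times M'$;
\item $\R^n$ with the metric $(1+\sigma e^{-|x|^2})|dx|^2$, for any small $\sigma>0$.
\end{enumerate}
Then for every admissible $\gamma$ and every $f\in H^\beta(M)$ with $\beta>\frac n{2(n+1)}-\e_n$,
\[
\lim_{t\to0}S_tf(\gamma_x(t))=f(x)\quad\text{for almost every }x\in M.
\]
In particular,
\[
\frac n{3(n+1)}\le\beta(M)\le\beta(\R^n)-\e_n\,.
\]
\end{corollary}

\begin{remark}
By (4), the exponent drops by a fixed amount under arbitrarily small perturbations of the flat metric. We do not determine $\beta(M)$ exactly, and our $\e_n$ is not explicit, because Section 4 argues by compactness.
\end{remark}

Section 2 collects the parametrix and the results that we quote. Section 3 contains the proof of Theorem \ref{counter}. The two geometric statements above are proved in Sections 4 and 5, and are combined into a weighted $L^2$ estimate in Section 6. Theorem \ref{main} and Corollary \ref{cor} are deduced in Section 7, and Section 8 lists some open problems.

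We put $d=n+1$ and write $z=(x,t)\in\R^d$. The symbols $\lesssim$, $\asymp$ and $O(\cdot)$ hide constants which may depend on the metric, but constants that appear in exponents depend only on $n$ unless stated otherwise. A quantity is \emph{negligible} if it is $O(R^{-N})$ for every $N$, when the data have $L^2$ norm at most one.

\section{Preliminaries}

\subsection{The parametrix and its wave packets}
Take normal coordinates at a point of $M$, and let $\Omega=[-4,4)^n$. For $z$ near $0$ and $\omega\in2\Omega$, let $\phi(z,\omega)$ solve
\[
\partial_t\phi=|\partial_x\phi|_g^2\,,\qquad\phi(x,0,\omega)=x\cdot\omega\,.
\]
We work in a small cube $\U\subset\R^d$ centered at $0$, and in slight enlargements of it. The level sets $\{z:\partial_\omega\phi(z,\omega)=y\}$ are called \emph{rays}. A ray $T$ is the graph of a geodesic $t\mapsto x_T(t)$ of constant speed, and we write $\omega_T$ for its parameter $\omega$. Its velocity at $z$ is
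\[
v(z,\omega)=-2g(x)^{-1}\partial_x\phi(z,\omega)\,.
\]
The maps $v(z,\cdot)$ are diffeomorphisms with uniform bounds.

The WKB construction \cite[Section 2]{BGT} gives a cut-off $\chi$ and an amplitude $\mathcal A(z,\omega)$, bounded in $C^\infty$ uniformly in large $R$ and with $|\mathcal A|\ge1/2$ on $\U\times2\Omega$, such that up to a negligible error
\begin{equation}\label{WKB}
S_{t/R}f(x)=R^{n/2}\int_\Omega e^{iR\phi(z,\omega)}\mathcal A(z,\omega)F(\omega)\,d\omega\,,\qquad z\in\U\,,
\end{equation}
in each of two situations. In the first, $F\in L^2(\Omega)$ is given and $f=\chi R^{n/2}\int e^{iRx\cdot\omega}F\,d\omega$. In the second, $f$ is given and has frequency $R$, and $F$ is a rescaled Fourier transform of $\chi f$, so that $\|F\|_2\lesssim\|\chi f\|_2$.

The construction in \cite{BGT} is for closed manifolds, but it is local. Indeed, for $\psi\in C_c^\infty$ the Fourier transform of $\lambda\mapsto e^{it\lambda^2/R}\psi(\lambda^2/R^2)$ is negligible outside a small interval when $t$ is small. So finite propagation speed for the wave equation lets us replace $M$ by a closed manifold containing the coordinate patch.

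If all $\omega$-derivatives of $b(z,\omega)$ are bounded on $2\Omega$, uniformly in $z$, then a Fourier series expansion gives, for any real phase $\Psi$,
\begin{equation}\label{series}
\Big|\int_\Omega e^{i\Psi}bF\,d\omega\Big|\lesssim\sum_{k\in\mathbb Z^n}(1+|k|)^{-2n}\Big|\int_\Omega e^{i\Psi}e^{i\pi k\cdot\omega/8}F\,d\omega\Big|\,.
\end{equation}
We may therefore drop the amplitude and study
\[
\E F(z)=R^{n/2}\int e^{iR\phi(z,\omega)}F(\omega)\,d\omega\,.
\]

Let $K$ be a large power of $2$ with $K\lesssim R^{1/2-\e}$. Let $\D_K$ be the set of dyadic cubes $\tau\subset\Omega$ of side $1/K$, with centers $\omega_\tau$. Write $F1_\tau=\int e^{-iRy'\cdot\omega}G(y')\,dy'$ and split the integral over the cubes $y+[0,1/K)^n$, $y\in K^{-1}\mathbb Z^n$. We label each piece by the ray $T=\{\partial_\omega\phi(z,\omega_\tau)=y\}$. Let $w_T$ be its squared $L^2$ norm, and let $F_T$ be its product with a bump function which equals $1$ on $\tau$ and is supported in $2\tau$. Then
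\[
F=\sum_TF_T\,,\qquad\sum_Tw_T=\|F\|_2^2\,,\qquad\Big\|\sum_{T\in W}F_T\Big\|_2^2\lesssim\sum_{T\in W}w_T
\]
for every subfamily $W$. By non-stationary phase, the rays at distance more than $C/K$ from $z$ contribute negligibly to $\E F(z)$. We denote by $\T_K$ the family of the $O(K^{2n})$ rays which pass near $\U$.

\subsection{Fourier Analysis on $\R^d$}
The first result is decoupling. The case $k<n$ follows from decoupling in $\R^{k+1}$ by an affine change of variables and Fubini's theorem.

\begin{lemma}[\cite{BD}]\label{dec}
Let $q$ be a quadratic form on $\R^n$ with eigenvalues in $[1/2,2]$. Let $0\le k\le n$ and $p=2(k+2)/k$. Let $\theta$ range over dyadic cubes of side $1/L$ in a unit cube which lie within $C/L$ of a $k$-dimensional affine subspace. If $\widehat{G_\theta}$ is supported within $L^{-2}$ of the graph of $q$ over $\theta$, then
\[
\Big\|\sum G_\theta\Big\|_p^2\le C_\e L^\e\sum\|G_\theta\|_p^2\,.
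\]
\end{lemma}

\begin{lemma}[{\cite[Theorem 6.2]{BCT}}]\label{bct}
For $1\le i\le d$, let $\Phi_i(w,\zeta)$ be smooth real phases and $\psi_i(w,\zeta)$ smooth cut-offs on $\R^d\times\R^n$. Suppose that the $d$ vectors $\bigwedge_{k}\partial_{\zeta_k}\nabla_w\Phi_i(w,\zeta^{(i)})$ have determinant at least $\nu$ in absolute value on the supports. Then for $\lambda\ge1$,
\[
\int\prod_{i=1}^d\Big|\int e^{i\lambda\Phi_i}\psi_iG_i(\zeta)\,d\zeta\Big|^{2/n}dw\le C\lambda^{-d+\e}\prod_{i=1}^d\|G_i\|_2^{2/n}\,.
\]
The constant depends on the phases only through $\nu$ and bounds for finitely many derivatives.
\end{lemma}

The next estimate is stated in \cite{DZ} on a ball. The usual spatial localization extends it to a slab.

\begin{lemma}[\cite{DZ}]\label{dz}
Suppose that $\nu(B(z,r))\le r^n$ for all $z\in\R^d$ and $r\ge1$, and that $\widehat f$ is supported in the unit ball. Then the Euclidean propagator satisfies, for $\lambda\ge1$,
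\[
\int_{|t|\le\lambda}|e^{it\Delta}f|^2\,d\nu\le C_\e\lambda^{n/d+\e}\|f\|_2^2\,.
\]
\end{lemma}

\subsection{Projections, varieties and sublevel sets}
We write $|X|_\theta$ for the $\theta$-covering number of $X$.

\begin{lemma}[{\cite{B1}; see also \cite[Theorem 1]{He}}]\label{proj}
Given $0<s<1$ and $\kappa>0$, there is $\e=\e(s,\kappa)>0$ such that the following holds for small $\theta$. Let $X$ be a subset of the unit disc and $\nu$ a probability measure on the circle. Suppose that $|X|_\theta\ge\theta^{-2s+\e}$ and that, for all balls of radius $r\ge\theta$,
\[
|X\cap B_r|_\theta\le\theta^{-\e}r^\kappa|X|_\theta\,,\qquad\nu(B_r)\le\theta^{-\e}r^\kappa\,.
\]
Then there is $e\in\operatorname{supp}\nu$ such that $|e\cdot X'|_\theta\ge\theta^{-s-\e}$ for every $X'\subset X$ with $|X'|_\theta\ge\theta^\e|X|_\theta$.
\end{lemma}

\begin{lemma}\label{alg}
\emph{(i) \cite[Theorem 4.1]{GK}} For a finite set $P\subset\R^d$ and $D\ge2$, there is a non-zero polynomial of degree at most $D$, with zero set $Z$, such that every component of $\R^d\setminus Z$ contains $O(D^{-d}\#P)$ points of $P$.

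\emph{(ii) \cite[Theorem 1]{BN}} For any such $Z$, the set $Z\cap[-1,1]^d$ is covered by the images of $O(D^C)$ maps $\Gamma:(0,1)^n\to Z$ with $\|\Gamma\|_{C^{n+4}}\lesssim1$.
\end{lemma}

We also use an elementary sublevel estimate. Let $B$ be a ball of radius between $1/N$ and $1$, and let $\|G\|_{C^{k+1}(2B)}\le N$, with $k\le d$. Then for $\lambda\le1$,
\begin{equation}\label{sublevel}
\Big|\Big\{x\in B:\ |G(x)|\le\lambda,\ \max_{1\le|\alpha|\le k}|\partial^\alpha G(x)|\ge1/N\Big\}\Big|\lesssim N^C\lambda^{1/k}.
\end{equation}
Indeed, on each ball of radius $cN^{-2}$ which meets this set, some directional derivative of order between $1$ and $k$ is $\gtrsim1/N$ in absolute value, and van der Corput's sublevel estimate applies on lines.

\section{A counter-example for general initial data}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $t_j\downarrow0$ enumerate the multiples of $R^{-10n}$ in $(0,1/R]$, for all dyadic $R$. Suppose that $S^*f=\sup_j|S_{t_j}f|$ is finite almost everywhere for every $f\in H^\beta$. By Nikishin's theorem \cite[Chapter VI]{GR}, there is a set $E$ of positive measure with
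\begin{equation}\label{weak}
\|S^*f\|_{L^{2,\infty}(E)}\lesssim\|f\|_{H^\beta}\,.
\end{equation}
Center the normal coordinates at a density point of $E$, and put $r=R^{-1/3}$ and $\phi_0=x\cdot\omega+t|\omega|^2$.

Take Bourgain's example \cite{B2} (see also \cite{P}) at frequency $\asymp rR=R^{2/3}$, in which the relevant times are $O(1/(rR))$, and rescale it. For any $\e>0$ we obtain $F\in L^2(\Omega)$ of norm one and a set $G\subset B(0,Cr)$ with $|G|\gtrsim r^nR^{-\e}$, such that
\begin{equation}\label{bourgain}
\sup_{0<t\le Cr}R^{n/2}\Big|\int e^{iR\phi_0}F\,d\omega\Big|\gtrsim r^{-n/2}R^{\frac n{3d}-\e}\,,\qquad x\in G\,.
\end{equation}
We may restrict the supremum to $t/R\in\{t_j\}$. Modulating $F$ translates $G$. Averaging over translations of size at most $r$, we may therefore assume that $|G\cap E|\ge|G|/2$.

Since $g_{ij}=\delta_{ij}+O(|x|^2)$, the difference $\phi-\phi_0$ and its $\omega$-derivatives are $O(|z|^3)$. So for $|z|\lesssim r$ we can apply \eqref{series} with $b=e^{iR(\phi_0-\phi)}/\mathcal A$, and with $\mathcal AF$ in place of $F$. By \eqref{WKB}, the left side of \eqref{bourgain} is then
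\[
\lesssim1+\sum_k(1+|k|)^{-2n}S^*f_k(x)\,,\qquad\|f_k\|_{H^\beta}\lesssim R^\beta\,.
\]
As $L^{2,\infty}$ is normable, \eqref{weak} gives $R^{\frac n{3d}-2\e}\lesssim R^\beta$. This is false for small $\e$ and large $R$.
\end{proof}

\section{Incidence estimates for transversal curves}
In this section a curve is a graph $T=\{(x_T(t),t):t\in J\}$ over an interval $J\subset[-1,1]$. A \emph{$(\delta,\eta)$-configuration} consists of:
\begin{itemize}
\item at most $\delta^{-3n}$ curves with $|\dot x_T|,|\ddot x_T|\le\delta^{-\eta}$, carrying weights $w_T\ge0$ with $\sum w_T\le1$;
\item a random point $z=(x,t)$ of a $\delta$-separated set $P\subset[-1,1]^n\times J$;
\item random curves $T_i$ with $|x_{T_i}(t)-x|\le\delta^{1-\eta}$, and numbers $\ell_i>0$ such that
\begin{equation}\label{rich}
\PP(z=p,\ T_i=T)\le w_T/\ell_i\quad\text{for all }p\text{ and }T\,.
\end{equation}
\end{itemize}
Informally, $T_i$ passes through at least $\ell_i$ points of $P$. We put $v_i=(\dot x_{T_i}(t),1)$.

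The first lemma is a form of the curved multilinear Kakeya inequality \cite{BCT,Li}. We prove it by an entropy version of Guth's argument \cite{G1}, because the second lemma needs that proof.

\begin{lemma}\label{kakeya}
For every $\e>0$ there is $\eta=\eta(n,\e)>0$ such that the following holds for $\delta<\eta$. If a $(\delta,\eta)$-configuration always satisfies $|v_1\wedge\dots\wedge v_k|\ge\delta^\eta$, then $\ell_1\cdots\ell_k\le\delta^{-\e}\#P$.
\end{lemma}

\begin{lemma}\label{gain}
There is $\eta_0=\eta_0(n)>0$ such that, for $\delta<\eta_0$, no $(\delta,\eta_0)$-configuration $T_0,\dots,T_d$ has all of the following properties:
\begin{enumerate}
\item $\#(P\cap B_r)\le\delta^{-\eta_0}(r/\delta)^n$ for all balls of radius $r\ge\delta$;
\item any $d$ of $v_0,\dots,v_d$ always have determinant at least $\delta^{\eta_0}$ in absolute value;
\item $\ell_i\ge\delta^{-n/d+\eta_0}$ for $0\le i\le d$;
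\item $\PP(v_0\in B_r\mid z,T_1,\dots,T_d)\le\delta^{-\eta_0}r^{1/6}$ for all balls of radius $r\ge\delta^{1/2}$.
\end{enumerate}
\end{lemma}

Both proofs start from a sequence of counter-examples with $\delta,\eta\to0$, and use entropy across scales in the manner of \cite{Ho}. For a random vector $Y$ and rational $a\ge0$, let $[Y]_a$ be the dyadic cube of side $\asymp\delta^a$ which contains $Y$, and put $z_a=[z]_a$.

We shall use countably many discrete variables, each with polynomially many values in $1/\delta$. After passing to a subsequence, the Shannon entropy of every finite tuple of them, divided by $\log(1/\delta)$, converges. The letter $H$ denotes this limit. We say that $Y'$ \emph{determines} $Y$ if $Y$ has $\delta^{-o(1)}$ possible values once $Y'$ is given; then $H(Y|Y')=0$. The functions
\[
h(a)=H(z_a)\,,\qquad h_i(a)=H(z_a\mid T_i)
\]
extend to non-decreasing Lipschitz functions on $[0,1]$ which vanish at $0$. By Gibbs' inequality, the entropy of $T_i$ is at most $\mathbb E\log(1/w_{T_i})$. By \eqref{rich}, that of $(z,T_i)$ is at least $\mathbb E\log(\ell_i/w_{T_i})$. Hence
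\begin{equation}\label{gibbs}
h_i(1)\ge\limsup\frac{\log\ell_i}{\log(1/\delta)}\,.
\end{equation}

\begin{proof}[Proof of Lemma \ref{kakeya}]
The entropy of $z$ is at most $\log\#P$. So by \eqref{gibbs}, it suffices to show that
\begin{equation}\label{mono}
h-(h_1+\dots+h_k)\quad\text{is non-decreasing.}
\end{equation}
Fix rationals $0<b\le a\le1-b$. Put $V=([v_1]_b,\dots,[v_k]_b)$ and $\G=(z_a,V)$. Complete the centers of the cubes $[v_i]_b$ to a basis of $\R^d$, using an orthonormal basis of their orthogonal complement. Let $Z=(Z_1,\dots,Z_d)$ be the coordinates, in this basis, of $\delta^{-a}(z-\text{center of }z_a)$.

The basis has condition number $\delta^{-o(1)}$. Inside $z_a$, the curve $T_i$ stays within $\delta^{a+b-o(1)}$ of a line parallel to the $i$-th basis vector. Thus, given $\G$ and for $u\le b$,
\begin{equation}\label{local}
\begin{gathered}
z_{a+u}\text{ and }[Z]_u\text{ determine each other,}\\
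T_i\text{ determines }[Z_j]_u\text{ for all }j\ne i\,.
\end{gathered}
\end{equation}
By the chain rule,
\[
\sum_{i\le k}H(z_{a+b}\mid\G,T_i)\le\sum_{i\le k}H\big([Z_i]_b\mid\G,([Z_j]_b)_{j\ne i}\big)\le H(z_{a+b}\mid\G)\,.
\]
Given $a'<a''$, we sum this over consecutive intervals $[a,a+b]$ which fill $[a',a'']$ up to a length $O(b)$. The sums telescope. Removing the conditioning on $V$ from the result costs $O(H(V))=O(b)$. Letting $b\to0$ gives \eqref{mono}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gain}]
We use $V$, $\G$ and $Z$ as above, with $k=d$. Define $c_2,\dots,c_d$ by requiring $v_0$ to be parallel to $v_1+\sum_{j\ge2}c_jv_j$. By (2), $|c_j|\le\delta^{-o(1)}$. Our list of variables consists of $z$, the $T_i$, and all rational discretizations of $z$, $v_i$, $c_j$, $Z_j$ and $Z_j-c_jZ_1$.

\smallskip
\emph{Step 1: Uniformization.} We may assume that for every finite tuple $Y$ from the list,
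\begin{equation}\label{uniform}
\text{with probability $1-o(1)$, the value taken by $Y$ has probability }\delta^{H(Y)+o(1)}.
\end{equation}
To arrange this for $m$ tuples, we discard their values of probability less than a large power of $\delta$, and pigeonhole the remaining probabilities dyadically. This produces an event $E$ with $\PP(E)\gtrsim(\log1/\delta)^{-m}$. Conditionally on $E$, each tuple has $O(1/p)$ values, each of probability $O(p/\PP(E))$, for some $p$. Letting $m\to\infty$ slowly and passing to a subsequence, we get \eqref{uniform} by conditioning on an event of probability $\delta^{o(1)}$.

This conditioning changes \eqref{rich} only by a factor $\delta^{-o(1)}$. It weakens the entropy bound implied by (4) by at most the conditional mean of $\log(1/\PP(E\mid z,T_1,\dots,T_d))$, which is at most $\log(1/\PP(E))$ by Jensen's inequality. So $h_i(1)\ge n/d$ for all $i$, and
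\begin{equation}\label{spread}
H([v_0]_b\mid z,T_1,\dots,T_d)\ge b/6\,,\qquad b\le1/2\,.
\end{equation}

By (1), $h(1)-h(a)\le n(1-a)$. For each $j$, the function $h-\sum_{i\ne j}h_i$ is non-decreasing by \eqref{mono}, vanishes at $0$, and is at most $0$ at $1$. So it vanishes identically. Comparing different $j$, we get
\begin{equation}\label{equal}
h_i=h/d\quad(0\le i\le d)\,,\qquad h(1)=n\,,\qquad h(a)\ge na\,.
\end{equation}

\smallskip
\emph{Step 2: $h'\ge1/6$ almost everywhere.} Let $0<b\le a<a'$ be rationals with $a'+b\le1$ and $h(a')>h(a)$. We claim that
\begin{equation}\label{chord}
h(a'+b)-h(a)\ge b/6\,.
\end{equation}
Let $z'$ be a copy of $z$ which is conditionally independent of it given $(z_a,T_0)$. By \eqref{equal}, $H(z_{a'}\mid z_a,T_0)>0$. So by \eqref{uniform}, with probability $1-o(1)$ the cube $z'_{a'}$ has conditional probability at most a fixed power of $\delta$. It follows that $|z-z'|\ge\delta^{a'}$ with probability $1-o(1)$.

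On this event, the chord from $z$ to the center of $z'_{a'+b}$ gives $v_0$ up to an error $\delta^{b-o(1)}$. The bending of $T_0$ contributes only $\delta^{a-o(1)}$ to this error. Since $z'_a=z_a$, we obtain
\[
h(a'+b)-h(a)\ge H(z'_{a'+b}\mid z)\ge H([v_0]_b\mid z)\,,
\]
and \eqref{chord} follows from \eqref{spread}.

Suppose that $h$ has a maximal interval of constancy, with left endpoint $a_1$. Then $a_1>0$ by \eqref{equal}. Letting $a\uparrow a_1$ and $a'\downarrow a_1$ in \eqref{chord}, with $b$ small and fixed, gives a contradiction. So $h$ is strictly increasing. Letting $a'\downarrow a$ in \eqref{chord} now shows that $h'\ge1/6$ almost everywhere.

Since $h(1)=n$, we have $1/6\le h'\le n$ on a set of positive measure. We fix $s\in(0,1)$ such that $sd$ belongs to the essential range of $h'$.

\smallskip
\emph{Step 3: One coefficient is spread out.} The functions
\[
g_j(u)=H([c_j]_u\mid z,T_1,\dots,T_d)
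\]
are non-decreasing, and $\sum_jg_j(u)\ge u/6$ for $u\le1/2$ by \eqref{spread}. Call a function $g$ \emph{large} if there is $\kappa\in(0,1)$ such that, for every $\sigma>0$, there are arbitrarily small rational $b$ with $g(u)\ge\kappa u$ on $[\sigma b,b]$. Then $\max_jg_j$ is large. Take a minimal set $I$ for which $\max_{j\in I}g_j$ is large, with constant $\kappa$, and let $j\in I$.

Suppose that $I\ne\{j\}$. By minimality there is $\sigma_0>0$ such that, for all small $u$, the interval $[\sigma_0u,u]$ contains a point $u'$ with $g_i(u')<\kappa u'$ for all $i\in I\setminus\{j\}$. If $\max_{i\in I}g_i(u)\ge\kappa u$ on $[\sigma\sigma_0b,b]$, we deduce that $g_j(u)\ge g_j(u')\ge\kappa\sigma_0u$ on $[\sigma b,b]$. So $g_j$ is large, against minimality. Hence a single function is large, say $g_2$, and we fix its constant $\kappa$.

\smallskip
\emph{Step 4: Choice of scales.} Let $1/\sigma$ be an integer which is large in terms of $s$ and $\kappa$. By Egorov's theorem, there is a compact set $W\subset(0,1)$ of positive measure such that
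\[
|h(a+u)-h(a)-sdu|\le\sigma u
\]
for all $a\in W$ and all sufficiently small $u>0$. Take a very small $b$ as in Step 3, so that $g_2(u)\ge\kappa u-\sigma b$ for $u\le b$. Put $V^+=(V,[v_0]_b)$ and
\[
\Psi(a)=H(V^+\mid z_a)+\sum_iH(V^+\mid z_a,T_i)\,.
\]
This function is continuous, non-increasing and $O(b)$. So $\int(\Psi(a)-\Psi(a+b))\,da=O(b^2)$. If $b$ is small enough, some $a\in W$ satisfies $\Psi(a)-\Psi(a+b)<\sigma b$, and also $b<a<1-b$. We replace $a$ by a nearby rational.

The increment of $\Psi$ is a sum of conditional mutual informations between $V^+$ and $z_{a+b}$. Hence, if $\G^*$ is either $\G$ or $\G^+=(z_a,V^+)$, and $u\le b$, then
\begin{equation}\label{window}
H(z_{a+u}\mid\G^*)=sdu+O(\sigma b)\,,\qquad H(z_{a+u}\mid\G^*,T_i)=su+O(\sigma b)\,.
\end{equation}
By \eqref{local}, each $[Z_i]_u$ has entropy at least $su-O(\sigma b)$ given $\G^*$ and the other coordinates. So the chain rule gives, for $Y=(Z_1,Z_2)$,
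\begin{equation}\label{planar}
H([Y]_u\mid\G^*)=2su+O(\sigma b)\,.
\end{equation}

Given $\G^+$, each $c_j$ is known up to $\delta^{b-o(1)}$, and $T_0$ determines $[Z_j-c_jZ_1]_b$ for all $j\ge2$. By \eqref{window},
\[
sb-O(\sigma b)\le H([Z_1]_b\mid\G^+,T_0)\le H\big([Y]_b\mid\G^+,[Z_2-c_2Z_1]_b\big)\,.
\]
Together with \eqref{planar}, this gives the first of the two bounds
\begin{equation}\label{small}
H([Z_2-c_2Z_1]_b\mid\G^+)\le sb+O(\sigma b)\,,\qquad H([c_2]_u\mid\G)\ge\kappa u-\sigma b\,.
\end{equation}
The second holds because $\G$ is a function of $z,T_1,\dots,T_d$.

\smallskip
\emph{Step 5: The contradiction.} Put $\theta=\delta^b$. By \eqref{uniform}, there is an event $E$ of probability $1-o(1)$ on which the conditional probabilities that correspond to \eqref{planar} and \eqref{small}, for $u\in\sigma b\mathbb Z\cap[0,b]$, all equal $\delta^{H+o(1)}$. Fix a value of $\G$ with $\PP(E\mid\G)\ge3/4$, and condition on it. Let $E'$ be the part of $E$ on which $\PP(E\mid\G^+)\ge1/2$. It has probability at least $1/2$.

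Let $X$ be the union of the squares $[Y]_b$ which occur on $E$, and let $\nu$ be the law of $c_2$ given $E'$. By \eqref{planar} and \eqref{small}, for $r\ge\theta$,
\[
|X|_\theta=\theta^{-2s+O(\sigma)},\qquad|X\cap B_r|_\theta\le\theta^{-O(\sigma)}r^{2s}|X|_\theta\,,\qquad\nu(B_r)\le\theta^{-O(\sigma)}r^\kappa.
\]
Let $c\in\operatorname{supp}\nu$, and take a value of $\G^+$ which occurs together with $c$ on $E'$. Let $X'$ be the union of the squares $[Y]_b$ which occur on $E$ with this value of $\G^+$. Then $|X'|_\theta\ge\theta^{-2s+O(\sigma)}$ by \eqref{planar}, while
\[
|\{y_2-cy_1:y\in X'\}|_\theta\le\theta^{-s-O(\sigma)}
\]
by \eqref{small}. Shrinking $X$ into the unit disc and normalizing the vectors $(-c,1)$ changes these bounds only by factors $\delta^{o(1)}$. For small $\sigma$, they contradict Lemma \ref{proj} with the parameters $s$ and $\min(\kappa,2s)$.
\end{proof}

\section{An incidence estimate for geodesics}
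From now on, the center of the coordinates is a curved point, and $\U$ is so small that a neighborhood of its closure projects to curved points. Curvature is used only in this section.

Put $A=nd^2$. For $0<a<1$, we call $E\subset\Omega$ \emph{$a$-thin} if, for every cube $\tau$ of side $r\in[a^A,a]$, the set $E\cap\tau$ lies within $a^{1/4}r$ of an affine subspace of dimension $n-2$. For a dyadic cube $Q\subset\R^d$ of side $\delta$, with center $z_Q=(x_Q,t_Q)$, and a ray $T$, we write $Q\sim T$ if $\dist(Q,T)\le C\delta$. Here $C$ is any fixed constant.

\begin{lemma}\label{geodesic}
There are $c_0,c_1>0$, depending only on $n$, such that the following holds when $a$ is sufficiently small and $\delta^{c_1}\le a$. Let $\mu$ be a measure on $\U$ with
\begin{equation}\label{column}
\mu(B(x,r)\times\R)\lesssim r^n\qquad(x\in\R^n,\ r\ge\delta)\,.
\end{equation}
Consider at most $\delta^{-3n}$ rays with weights $w_T\ge0$, $\sum w_T\le1$. Then to each dyadic $\delta$-cube $Q$ one can attach a set $E_Q$, which is the union of an $a$-thin set and an $a^{2(A+1)}$-thin set, so that
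\[
\sum_Tw_T\sum_{Q\sim T,\ \omega_T\notin E_Q}\mu(Q)\lesssim\delta^{n-1+c_0}\,.
\]
\end{lemma}

\begin{proof}
We choose $1\ll C_1\ll C_2\ll C_3\ll1/\kappa$, in this order and depending only on $n$, and set
\[
D=\delta^{-\kappa},\quad\rho=D^{-C_1},\quad\rho'=D^{-C_2},\quad\sigma=D^{-C_3},\quad c_0=\frac\kappa{5n}\,,\quad\lambda=a^{A+1}.
\]
The constant $c_1$ is chosen last.

A ray is incident to $O(1/\delta)$ cubes. So we may restrict attention to the set $P$ of cubes with $\mu(Q)\ge\delta^{n+c_0}$, and $\#P\lesssim\delta^{-n-c_0}$. As $\mu(Q)\lesssim\delta^n$, it suffices to achieve
\begin{equation}\label{count}
\sum_{Q\in P}\ \sum_{T\sim Q,\ \omega_T\notin E_Q}w_T\lesssim\delta^{-1+c_0}\,.
\end{equation}
We shall define $E_Q$ as the preimage under $v(z_Q,\cdot)$ of a set $V_Q$ of velocities. On a cube of side $r$ this map is affine up to $O(r^2)$. In particular, the preimage of an $O(\lambda)$-neighborhood of an $(n-2)$-dimensional affine subspace is $a$-thin.

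\smallskip
\emph{Step 1: Small sets of cubes.} Among the closed $\lambda$-neighborhoods of $(n-2)$-dimensional affine subspaces, let $V_Q^0$ minimize
\[
b(Q)=\sum_{T\sim Q,\ v(z_Q,\omega_T)\notin V_Q^0}w_T\,.
\]
Let $P'\subset P$, and let $W(P')$ be the total weight of the rays incident to some cube of $P'$. We claim that
\begin{equation}\label{few}
\sum_{Q\in P'}b(Q)\lesssim\delta^{-c_0}(\#P')^{1/n}W(P')\,.
\end{equation}
Cubes with $b(Q)\le\delta^dW(P')$ are harmless. At a logarithmic cost we may then assume that $b(Q)\asymp b$ on $P'$. Choose $Q\in P'$ uniformly. Then choose $T_1,\dots,T_n\sim Q$ in succession, with probabilities proportional to their weights, subject to $v(z_Q,\omega_{T_i})$ being more than $\lambda$ away from the affine span of the earlier velocities.

At each stage the available weight is at least $b(Q)$. So \eqref{rich} holds for the weights $w_T/W(P')$, with $\ell_i\asymp b\,\#P'/W(P')$. Also $|v_1\wedge\dots\wedge v_n|\gtrsim\lambda^{n-1}$. For small $c_1$, Lemma \ref{kakeya} gives \eqref{few}.

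In particular, any collection of cubes of $P$ of total mass $O(1/D)$ can be disposed of by taking $V_Q=V_Q^0$. It contributes $O(\delta^{-1-2c_0}D^{-1/n})$ to \eqref{count}, which is acceptable.

\smallskip
\emph{Step 2: The cells.} As in \cite{G2}, apply Lemma \ref{alg}(i) to the centers of the cubes of $P$. Call $Q$ a \emph{wall cube} if $\dist(z_Q,Z)\le C'\delta$, with $C'$ large. Group the other cubes by the components of $\R^d\setminus Z$, and take $V_Q=V_Q^0$ for them.

By Jackson's theorem, each $x_T$ is within $\delta$ of a polynomial of degree at most $\delta^{-c_0}$. If $T$ is incident to a group, then the graph of this polynomial enters the corresponding component. So $T$ is incident to $O(D\delta^{-c_0})$ groups. By \eqref{few}, the groups together contribute
\[
\lesssim\delta^{-c_0}\big(D^{-d}\delta^{-n-c_0}\big)^{1/n}D\delta^{-c_0}\le\delta^{-1-3c_0}D^{-1/n}\le\delta^{-1+c_0}\,.
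\]

\smallskip
\emph{Step 3: The wall as a union of graphs.} Let $\Gamma=(\Gamma_x,\Gamma_t)$ be a chart from Lemma \ref{alg}(ii). Call a parameter $p$ \emph{degenerate} if it is within $\rho$ of the boundary of $(0,1)^n$, or if the least singular value of $D\Gamma_x(p)$ is at most $\rho$. In the latter case, $\Gamma_x$ maps a $\rho$-cube containing $p$ into a box of dimensions $O(\rho)\times\dots\times O(\rho)\times O(\rho^2)$. So the image under $\Gamma_x$ of the degenerate parameters is covered by $O(\rho^{1-2n})$ balls of radius $\rho^2$. By \eqref{column}, the wall cubes within $C'\delta$ of the image of a degenerate parameter of some chart have total mass $O(D^C\rho)=O(1/D)$. We dispose of them by Step 1.

Apply the inverse function theorem at the points of a $\rho^3$-net of the other parameters. We obtain at most $\rho^{-C}$ functions $h=\Gamma_t\circ\Gamma_x^{-1}$, each defined on a ball of radius $\asymp\rho^2$, with $\|h\|_{C^{n+4}}\le\rho^{-C}$. To each remaining cube $Q$ we can assign one of them, so that $x_Q$ is within $O(\rho^3)$ of the center of the ball and
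\[
|h(x_Q)-t_Q|\le\rho^{-C}\delta\,.
\]

\smallskip
\emph{Step 4: The Hessian is rarely small.} By the Ricci identity, $\mathcal R(\cdot,\cdot)\nabla h$ is the antisymmetrization of $\nabla\Hess h$. Differentiating $j$ times, we see that $(\nabla^j\mathcal R)\nabla h$ is a linear combination, with bounded coefficients, of derivatives of $\Hess h$ of order at most $j+1$. All our points are curved, so by compactness
\begin{equation}\label{ricci}
|dh|\lesssim\sum_{|\alpha|\le n+1}|\partial^\alpha\Hess h|\,.
\end{equation}
Fix $c>0$ so small that $c|v|\le1/2$ for all velocities $v$. By \eqref{ricci} and \eqref{sublevel}, applied to the components of $\Hess h$, the set where $|dh|\ge c/2$ and $|\Hess h|\le2\rho'$ has measure at most $\rho^{-C}(\rho')^{1/d}$ in the inner half of the ball. We sum over $h$ and use \eqref{column} with $r\asymp\delta$. The cubes with $|dh(x_Q)|\ge c$ and $|\Hess h(x_Q)|\le\rho'$ then have total mass $O(1/D)$, and we dispose of them as well.

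\smallskip
\emph{Step 5: Rays without second order contact.} For each cube which is left, put
\[
V_Q=\big\{v:\ |dh_{x_Q}(v)-1|\le\sigma,\ |\Hess h_{x_Q}(v,v)|\le\sigma\big\}\,.
\]
Fix $T$ and $h$, and let $G(t)=h(x_T(t))-t$. Since $x_T$ is a geodesic,
\[
G'=dh(\dot x_T)-1\,,\qquad G''=\Hess h(\dot x_T,\dot x_T)\,.
\]
Suppose that $Q\sim T$ is assigned to $h$ and $\omega_T\notin E_Q$. Then $|G|\le\rho^{-C}\delta$ and $|G'|+|G''|\ge\sigma/2$ for $|t-t_Q|\le\delta$. By \eqref{sublevel}, applied on intervals of length $\rho^3$, these times have measure at most $\sigma^{-C}\delta^{1/2}$. Summing over $h$, we find at most $\sigma^{-C}\delta^{-1/2}\le\delta^{-3/4}$ such cubes for each $T$. This proves \eqref{count}.

\smallskip
\emph{Step 6: Thinness.} It remains to check that the sets of Step 5 have the required form. If $|dh(x_Q)|<c$, then $E_Q$ is empty. Otherwise the hyperplane $\Pi=\{v:dh_{x_Q}(v)=1\}$ is at distance between $\rho^C$ and $1/c$ from the origin, and $|\Hess h(x_Q)|>\rho'$.

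A quadratic form is determined by its restriction to $\Pi$. More precisely, in orthonormal coordinates on $\Pi$ centered at the point closest to the origin, the restriction of $\Hess h_{x_Q}$ has a coefficient of size at least $\rho^C\rho'$. Let $p$ be this restriction divided by its largest coefficient. Every velocity in $V_Q$ is then within $\sigma^{1/2}$ of a bounded part of $\{v\in\Pi:|p(v)|\le\sigma^{1/2}\}$. We split this set in two.

If the part where $|\nabla p|\le\lambda$ is non-empty, then $|\nabla^2p|\gtrsim1$, by the normalization of $p$. As $\nabla p$ is affine, this part lies within $O(\lambda)$ of a hyperplane of $\Pi$. It gives an $a$-thin set.

For the part where $|\nabla p|>\lambda$, put $\tilde a=\lambda^2=a^{2(A+1)}$ and let $\tilde a^A\le r\le\tilde a$. For small $c_1$ we have $\sigma^{1/2}\le\tilde a^{A+1}$. By Taylor's formula, the intersection of this part with a ball of radius $O(r)$ lies within
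\[
O\big((\sigma^{1/2}+r^2)/\lambda\big)=O(\tilde a^{1/2}r)
\]
of a hyperplane of $\Pi$. It gives an $\tilde a$-thin set.
\end{proof}

\section{A weighted $L^2$ estimate}
This section proves the local form of Theorem \ref{main}. In flat space, the sharp power of $R$ in the following statement is $n/d$.

\begin{theorem}\label{weighted}
There is $c_*=c_*(n)>0$ such that the following holds. Let $\mu$ be a finite sum of point masses in $\U$, each of mass $R^{-n}$, with
\begin{align}
\mu(B(z,r))&\lesssim r^n\qquad(r\ge1/R)\,,\label{M1}\\
\mu(B(x,r)\times\R)&\lesssim r^n\qquad(r\ge R^{-1/2})\,.\label{M2}
\end{align}
Then for all $F\in L^2(\Omega)$,
\[
\int|\E F|^2\,d\mu\lesssim R^{n/d-c_*}\|F\|_2^2\,.
\]
\end{theorem}

We normalize $\|F\|_2\le1$ and put $u_\tau=\E(F1_\tau)$. Let $\e>0$ be much smaller than all the other exponents, and let $L$ be a power of $2$ which is large in terms of $\e$ and independent of $R$. The numbers $\Lambda\asymp R^\e$, $K_*\asymp R^{1/2}/\Lambda$ and all scales $K$ will be powers of $L$. We put $K^+=L^{n+2}K$, and write $X\lessapprox Y$ if $X\le C_\e R^{C\e}Y$ up to a negligible error. Until the proof of Theorem \ref{weighted}, $\mu$ is any measure satisfying \eqref{M1}.

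\subsection{The broad-narrow iteration}
This subsection adapts the argument of \cite{DZ}. We freeze the coefficients on small boxes, as in \cite{BHS}.

Let $\Lambda\le K\le K_*$ and $\tau\in\D_K$. Put $\lambda=R/K^2\gtrsim\Lambda^2$, and use the variables
\[
y=\partial_\omega\phi(z,\omega_\tau)\,,\qquad w=(Ry/K,\ Rt/K^2)\,,\qquad\zeta=K(\omega-\omega_\tau)\,.
\]
By Taylor's formula, with $G$ uniformly smooth,
\begin{equation}\label{rescale}
R\phi(z,\omega)-R\phi(z,\omega_\tau)=(Ry/K)\cdot\zeta+\lambda G(y,t,\zeta)\,.
\end{equation}
The $w$-gradient of \eqref{rescale} is $(\zeta,q_z(\zeta))+O(1/K)$, with the same bound for the $\zeta$-derivatives of the error. Here $q_z$ is a quadratic form close to $|\zeta|^2$ which depends smoothly on $z$. The $w$-derivatives of order $m\ge2$ are $O(\lambda^{1-m})$.

A \emph{$\tau$-box} $B$ is a cube of the $\Lambda$-grid in the variable $w$, and its dilates $mB$ are taken in that variable. In the variable $z$ it is a curved tube of width $\Lambda K/R$ and length $\Lambda K^2/R$, so $R|B|\asymp\Lambda^dK^{n+2}R^{-n}$. Covering $4B$ by $O(K)$ balls, we get from \eqref{M1}
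\begin{equation}\label{density}
\varrho_B:=\frac{\mu(4B)}{R|B|}\lesssim\frac1K\,.
\end{equation}

On $8B$, the gradient of \eqref{rescale} is $(\zeta,q_B(\zeta))+O(1/\Lambda)$ for a fixed form $q_B$. Let $F'$ be supported in $2\tau$, and multiply $\E F'$ by $e^{-iR\phi(z,\omega_\tau)}$ and by a smooth cut-off adapted to $8B$. The Fourier transform in $w$ of the product is negligible outside the $\Lambda^{-1/2}$-neighborhood of the corresponding part of the graph of $q_B$. This has two consequences. First, Lemma \ref{dec} applies to the children of $\tau$ in $\D_{KL}$, with $L^p(4B)$ on the left and $L^p(8B)$ on the right. Second, Bernstein's inequality gives
\begin{equation}\label{bernstein}
\|\E F'\|_{L^\infty(mB)}^q\lessapprox\frac1{|B|}\int_{2mB}|\E F'|^q\,,\qquad m\in\{1,2,4\},\quad q\in\{2,2/n\}\,.
\end{equation}

For $0\le k\le n$, define
\[
I_K^k(F,\mu)=R\sum_{\tau\in\D_K}\sum_B\varrho_B^{2/(k+2)}\|u_\tau\|_{L^2(4B)}^2\,,
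\]
where $B$ runs over the $\tau$-boxes. By the Cauchy-Schwarz inequality, \eqref{bernstein} and \eqref{density},
\begin{equation}\label{start}
\int|\E F|^2d\mu\lessapprox K^nI_K^k\,,\qquad I_K^{n-2}\lesssim K^{-2/(nd)}I_K^{n-1}\,.
\end{equation}
The second inequality is the gain from codimension two.

We say that cubes $\theta_0,\dots,\theta_d\in\D_{K^+}$ contained in $\tau$ are \emph{in general position} if any $d$ of their centers span a parallelepiped of volume at least $(KL)^{-n}$. Summing over all such tuples, define
\[
\Br_K(F,\mu)=R\sum_{\tau\in\D_K}\sum_{(\theta_i)}\sum_B\varrho_B^{2/d}\,|B|\min_i\|u_{\theta_i}\|_{L^\infty(4B)}^2\,.
\]

\begin{lemma}\label{iterate}
Let $\Lambda\le K_1\le K_2\le K_*$.

\emph{(i)} Suppose that for all $K_1\le K<K_2$ and $\tau\in\D_K$, the children of $\tau$ on which $F\ne0$ lie within $C_n/(KL)$ of a $k$-dimensional affine subspace. Then $I_{K_1}^k\lessapprox I_{K_2}^k$. For $k=n$ the hypothesis is empty.

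\emph{(ii)} For every $F$, we have $I_{K_1}^{n-1}\lessapprox I_{K_2}^{n-1}+\sum_{K_1\le K<K_2}\Br_K$.
\end{lemma}

\begin{proof}
Let $p=2(k+2)/k$, so that $1-2/p=2/(k+2)$, and put
\[
J_K(m)=R^{2/p}\sum_{\tau\in\D_K}\sum_B\mu(mB)^{1-2/p}\|u_\tau\|_{L^p(mB)}^2\,.
\]
H\"older's inequality gives $I_K^k\lesssim J_K(4)$, and \eqref{bernstein} gives $J_K(2)\lessapprox I_K^k$.

Let $\tau'$ be a child of $\tau$. The $y$-coordinates attached to $\tau$ and $\tau'$ differ by a function whose gradient is $O(1/K)$. So if the center of a $\tau$-box $B$ lies in a $\tau'$-box $B'$, then $8B\subset2B'$, because $L$ is large. Summing over these $B$, we get by H\"older's inequality and bounded overlap
\[
\sum_B\mu(4B)^{1-2/p}\|u_{\tau'}\|_{L^p(8B)}^2\le C\mu(2B')^{1-2/p}\|u_{\tau'}\|_{L^p(2B')}^2\,.
\]
In case (i), Lemma \ref{dec} therefore gives
\[
J_K(4)\le C_\e L^\e J_{KL}(2)\le L^{2\e}J_{KL}(2)\,,
\]
since $C_\e$ does not depend on $L$. Iterating this proves (i).

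For (ii), take $k=n-1$ and fix $\tau$ and $B$. All norms will be in $L^p(4B)$. In each child $\tau'$, select the cube $\theta\in\D_{K^+}$ for which $\|u_\theta\|$ is largest, and mark its center. We choose children $\tau_0,\dots,\tau_d$ in succession. A child is eligible if its marked point is more than $1/(KL)$ away from every affine subspace spanned by at most $n$ of the marked points already chosen. At each stage we take the eligible child with the largest $\|u_{\tau'}\|$, and we stop early if there is none.

The children which are not eligible at the last stage lie within $C_n/(KL)$ of $O_n(1)$ hyperplanes, and Lemma \ref{dec} applies to them. If there are other children, then $d+1$ cubes $\theta_i\subset\tau_i$ in general position have been selected, and those children satisfy
\[
\|u_{\tau'}\|\le\min_i\|u_{\tau_i}\|\le L^C\min_i\|u_{\theta_i}\|\,.
\]
Hence $J_K(4)\le L^{2\e}J_{KL}(2)+L^C\Br_K$, and we iterate again.
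\end{proof}

For $T\in\T_K$, let $T^*$ be the $C/K$-neighborhood of $T$, with $C$ a large constant. Put $m_T=K^{n-1}\mu(T^*)$. By \eqref{M1}, $m_T\lesssim1$.

\begin{lemma}\label{terminal}
For $0\le k\le n$ and $\Lambda\le K<K_*$,
\[
I_{K_*}^k\lessapprox R^{\frac{k+1}{k+2}}\sum_{T\in\T_{K_*}}w_Tm_T^{2/(k+2)}\,,\qquad\Br_K\lessapprox R^{n/d}\sum_{T\in\T_{K^+}}w_Tm_T^{1/d}\,.
\]
\end{lemma}

\begin{proof}
At scale $K_*$, only $O(1)$ packets of $u_\tau$ contribute on $4B$. For each of them $4B\subset T^*$, so that $\varrho_B\lessapprox R^{-1/2}m_T$. Also $\|\E F_T\|_{L^2(T^*)}^2\lesssim R^nK_*^{-2n}w_T\lessapprox w_T$. This gives the first bound.

For the second, fix $\tau$ and $(\theta_i)$. Group the $\tau$-boxes according to the cube of side $1/K$ which contains the $y$-coordinate of their center. On the boxes of one group we may replace $u_{\theta_i}$ by $\E F_i$, where $F_i$ is a sum of $O_L(1)$ packets from $\T_{K^+}$. Let $W$ be the total weight of these packets, over all $i$. Each packet $T$ is used for $O(1)$ groups, and $T^*$ contains $4B$ for every box of such a group. By \eqref{density}, for each of these $T$,
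\[
\sum_B\varrho_B^2\lessapprox K^{-1}R^nK^{-n-2}\mu(T^*)=R^nK^{-2d}m_T\,.
\]

The group lies in a ball $B(w_0,C\lambda)$ in the variable $w$. After absorbing a modulation into the data, \eqref{rescale} has the form $\lambda\Phi((w-w_0)/\lambda,\zeta)$, with $\Phi$ uniformly smooth. General position gives the hypothesis of Lemma \ref{bct} on the cubes $2\theta_1,\dots,2\theta_d$, with $\nu\asymp L^{-n}$. It persists if each factor is translated by its own vector of length $O(\Lambda)$ in $w$, because $\Lambda/\lambda\lesssim1/\Lambda$. Using \eqref{bernstein} with $q=2/n$ and averaging over these translations, we get
\[
\sum_B\prod_{i=1}^d\|\E F_i\|_{L^\infty(4B)}^{2/n}\lessapprox\big((R/K)^nW\big)^{d/n}\,.
\]
By H\"older's inequality, the group contributes to $\Br_K$
\[
\lessapprox K^{n+2}R^{-n}\Big(\sum_B\varrho_B^2\Big)^{1/d}(R/K)^nW\lessapprox R^{n/d}\sum w_Tm_T^{1/d}\,,
\]
where the last sum is over its packets. Summing over the groups, the tuples and $\tau$ completes the proof.
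\end{proof}

Lemmata \ref{iterate}(ii) and \ref{terminal} show that, for $\Lambda\le K_0\le K_*$,
\begin{equation}\label{tail}
I_{K_0}^{n-1}(F,\mu)\lessapprox R^{n/d}\sum_{K_0\le K\le K_*^+}\ \sum_{T\in\T_K}w_Tm_T^{1/d}\lessapprox R^{n/d}\,.
\end{equation}

\subsection{A gain for transversal waves}
We first show that concentration in frequency gives a gain.

\begin{lemma}\label{cap}
If $F'$ is supported in a cube of side $r\in[R^{-1/4},1]$ and $Q$ is a cube of side $O(1/K_*)$, then
\[
\int_Q|\E F'|^2d\mu\lessapprox r^{1/3}R^{n/(2d)}\|F'\|_2^2\,.
\]
\end{lemma}

\begin{proof}
We may assume that $Q$ has side $R^{-1/2}$. By \eqref{series}, we may then replace $\phi$ by its first order Taylor polynomial in $z$ at $z_Q$. Since $\nabla_z\phi(z_Q,\omega)=(\xi,|\xi|_g^2)$ with $\xi=\partial_x\phi(z_Q,\omega)$, a change of variables and a dilation by $R$ give a Euclidean solution on a time interval of length $R^{1/2}$. It is integrated against a measure which gives mass $O(\rho^n)$ to balls of radius $\rho\ge1$.

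Now rescale parabolically by $r$. The preimage of a ball of radius $\rho\ge1$ is covered by $O(1/r)$ balls of radius $\rho/r$, and so has mass $O(r^{-d}\rho^n)$. Lemma \ref{dz} gives the constant
\[
r^n\,r^{-d}\,(r^2R^{1/2})^{n/d}=r^{(n-1)/d}R^{n/(2d)}\le r^{1/3}R^{n/(2d)}\,.\qedhere
\]
\end{proof}

\begin{lemma}\label{broad}
There is $c_2=c_2(n)>0$ such that the following holds for $0<\kappa\le c_2$. Let $\theta_0,\dots,\theta_d$ be dyadic cubes of side between $1/K_*$ and $1/2$. Suppose that for all $z$ and all $\omega_i\in\theta_i$, any $d$ of the vectors $(v(z,\omega_i),1)$ have determinant at least $R^{-c_2}$ in absolute value. Put $u_i^*(z)=\sup_{|z'-z|\le R^{\kappa-1}}|u_{\theta_i}(z')|$. Then
\[
\int\min_i(u_i^*)^2\,d\mu\lessapprox R^{n/d-c_2+n\kappa}\,.
\]
\end{lemma}

\begin{proof}
Put $\delta=1/K_*$, $\eta=\eta_0/2$ and $\eta'=\eta/(12(n+2))$, where $\eta_0<1/2$ is as in Lemma \ref{gain}. For a dyadic $\delta$-cube $Q$, let $\T_i(Q)$ be the set of $T\in\T_{K_*}$ with $T\sim Q$ and $\omega_T\in\theta_i$. Let $e_i(Q)$ be its total weight.

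Call a dyadic cube in $\Omega$ of side $r\in[\delta^{1/2},\delta^\eta]$ \emph{popular} for $Q$ if the rays of $\T_0(Q)$ with $\omega_T$ in this cube have weight at least $r^{1/6}e_0(Q)$. Let $\T_0'(Q)$ consist of the rays of $\T_0(Q)$ for which $\omega_T$ lies in no popular cube, and let $e_0'(Q)$ be its weight.

We discard the cubes for which $\mu(Q)$ or some $e_i(Q)$ is less than $R^{-10d}$. The others fall into $O((\log R)^C)$ classes $P$. In each class $\mu(Q)\asymp m$ and $e_i(Q)\asymp e_i$, and the inequality
\begin{equation}\label{conc}
e_0'(Q)\le\delta^{\eta/6}e_0(Q)
\end{equation}
holds either for all cubes or for none. Fix a class, and put
\[
\ell_i=e_i\,\#P\,,\qquad\mathcal I=R^{-n\kappa}\sum_{Q\in P}\int_Q\min_i(u_i^*)^2d\mu\,.
\]
Choose $Q\in P$ uniformly, and then $T_i\in\T_i(Q)$ independently, with probabilities proportional to the weights. Since $\#P\lesssim1/m$, Lemma \ref{kakeya} gives, for small $c_2$,
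\begin{equation}\label{product}
\prod_{i\ne j}\ell_i\lesssim\delta^{-\eta'}/m\qquad(0\le j\le d)\,.
\end{equation}

Let $\mu_i$ be $R^{-n\kappa}$ times the image of $\mu|_{\bigcup P}$ under a measurable map which sends $z$ to a point where $u_i^*(z)$ is attained. Then $\mu_i$ satisfies \eqref{M1}, and $\mathcal I\le\int|u_{\theta_i}|^2d\mu_i$ for every $i$. We treat four cases, in each of which the earlier ones are excluded.

\smallskip
\emph{Case 1: $m\le\delta^{n+\eta'}$.} Take $i$ with the least $\ell_i$. For the measure $\mu_i$, we get from \eqref{product}
\[
\sum_{\omega_T\in\theta_i}w_Tm_T\lesssim\delta^{1-n}m\ell_i\lesssim\delta^{1-n-\eta'/d}m^{n/d}\le\delta^{(1+\eta')/d}\,.
\]
We apply \eqref{start} with $K=\Lambda$, and then Lemmata \ref{iterate}(i) and \ref{terminal}, all with $k=n$. By H\"older's inequality,
\[
\mathcal I\lessapprox R^{\frac{n+1}{n+2}}\delta^{\frac{2(1+\eta')}{d(n+2)}}\lessapprox R^{n/d}\delta^{\frac{2\eta'}{d(n+2)}}\,.
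\]

\smallskip
\emph{Case 2: $\ell_i\le\delta^{-n/d+\eta'}$ for some $i$.} Lemma \ref{cap} with $r=1$, applied to the packets of $\T_i(Q)$ on each $3Q$, gives $\mathcal I\lessapprox R^{n/(2d)}\ell_i\lessapprox R^{n/d}\delta^{\eta'}$.

\smallskip
\emph{Case 3: \eqref{conc} holds.} By \eqref{product}, $\ell_0\lesssim\delta^{-n/d-(n+2)\eta'}=\delta^{-n/d-\eta/12}$. Split $\T_0(Q)$ into $\T_0'(Q)$ and the families given by the maximal popular cubes. There are at most $r^{-1/6}$ popular cubes of side $r$. By the Cauchy-Schwarz inequality and Lemma \ref{cap},
\[
\int_{3Q}|u_{\theta_0}|^2d\mu_0\lessapprox R^{n/(2d)}\Big(e_0'(Q)+\max_{r\le\delta^\eta}r^{-1/6}r^{1/3}e_0(Q)\Big)\lesssim R^{n/(2d)}\delta^{\eta/6}e_0\,.
\]
Hence $\mathcal I\lessapprox R^{n/d}\delta^{\eta/12}$.

\smallskip
\emph{Case 4: \eqref{conc} fails.} We now choose $T_0$ from $\T_0'(Q)$ instead of $\T_0(Q)$. Then \eqref{rich} holds with numbers comparable to $\delta^{\eta/6}\ell_0,\ell_1,\dots,\ell_d$, which gives property (3) of Lemma \ref{gain}. Property (1) follows from \eqref{M1} and $m>\delta^{n+\eta'}$, and (2) holds by hypothesis. Since the popular cubes have been removed, the conditional probability that $v_0$ lies in a ball of radius $r\ge\delta^{1/2}$ is $O(\delta^{-\eta/6}r^{1/6})$. This is (4). So this case does not occur for large $R$.

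\smallskip
In all cases $\mathcal I\lessapprox R^{n/d-c_2}$, if $c_2$ is small.
\end{proof}

\subsection{Combining the two gains}

\begin{proof}[Proof of Theorem \ref{weighted}]
Let $\kappa$ be a small multiple of $c_2$, and put $K_0\asymp R^{\kappa/3}$ and $a=K_0^{-c_1}$. We may assume that $2A(A+1)c_1<1$. For each $K\in[K_0,K_*^+]$, apply Lemma \ref{geodesic} to $\T_K$ with $\delta=1/K$. This is allowed by \eqref{M2}.

Let $Q$ range over the dyadic cubes of side $1/K_*^+$, and let $\mu_Q$ be the restriction of $\mu$ to $Q$. The lemma attaches $O(\log R)$ thin sets $E_1,E_2,\dots$ to $Q$ and its ancestors. Call $\theta\in\D_{K_0}$ \emph{free} for $Q$ if it meets none of them. Write $F=\sum_{j\ge0}F^{Q,j}$, where $F^{Q,0}$ is the restriction of $F$ to the free cubes, and $F^{Q,j}$ is its restriction to those cubes of $\D_{K_0}$ which meet $E_j$ but no earlier set.

Let $j\ge1$, so that $E_j$ is $\tilde a$-thin with $\tilde a\in\{a,a^{2(A+1)}\}$. Let $K_1$ and $K_2$ be the smallest and the largest power of $L$ in $[\tilde a^{-1},\tilde a^{-A}]$. Then $\Lambda\le K_1\le K_2\le K_0$, and Lemma \ref{iterate}(i) applies to $F^{Q,j}$ with $k=n-2$. By \eqref{start},
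\[
\int|\E F^{Q,j}|^2d\mu_Q\lessapprox K_1^nK_2^{-2/(nd)}I_{K_2}^{n-1}(F^{Q,j},\mu_Q)\lesssim a\,I_{K_2}^{n-1}(F^{Q,j},\mu_Q)\,,
\]
since $A=nd^2$. We continue from $K_2$ to $K_0$ by Lemma \ref{iterate}(ii). For $j=0$ we use \eqref{start} with $K=\Lambda$, and Lemma \ref{iterate}(ii) from $\Lambda$ to $K_0$.

At scales $K\le K_0$, the sets $4B$ have diameter at most $R^{\kappa-1}$, and so meet $O(1)$ cubes $Q$. Let $\mu_\theta$ be the sum of the $\mu_Q$ for which $\theta$ is free. Summing over $Q$, we obtain
\begin{multline}\label{three}
\int|\E F|^2d\mu\lessapprox a\,I_{K_0}^{n-1}(F,\mu)+\sum_{\theta\in\D_{K_0}}I_{K_0}^{n-1}(F1_\theta,\mu_\theta)\\
+\sum_j\sum_{\Lambda\le K<K_0}\sum_Q\Br_K(F^{Q,j},\mu_Q)\,.
\end{multline}
By \eqref{tail}, the first term is $\lessapprox K_0^{-c_1}R^{n/d}$.

For the second term, we apply the first inequality of \eqref{tail} to each $\theta$. Let $\theta(T)\in\D_{K_0}$ contain $\omega_T$. If a dyadic cube $Q'$ of side $1/K$ has positive $\mu_{\theta(T)}$-measure, then $\omega_T\notin E_{Q'}$. So by H\"older's inequality and Lemma \ref{geodesic}, the second term is
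\[
\lessapprox R^{n/d}\sum_{K_0\le K\le K_*^+}\Big(K^{n-1}\sum_{T\in\T_K}w_T\,\mu_{\theta(T)}(T^*)\Big)^{1/d}\lesssim K_0^{-c_0/d}R^{n/d}\,.
\]

In the third term, each box which contributes has $\mu_Q(4B)\ge R^{-n}$, so that $R|B|\varrho_B^{2/d}\lessapprox K_0^{n+2}\mu_Q(4B)$. Each $F^{Q,j}1_{\theta_i}$ is a sum of $O(K_0^n)$ functions $F1_{\theta_i'}$, with $\theta_i'\in\D_{K_0^+}$ contained in $\theta_i$. There are $O(K_0^C)$ tuples $(\theta_i')$ in all. On $\tau\in\D_K$ the map $v(z,\cdot)$ is affine up to $O(K^{-2})$, and $K\ge\Lambda$. So for these tuples, the determinants in Lemma \ref{broad} are $\gtrsim(KL)^{-n}$, and hence at least $R^{-c_2}$. By that lemma, the third term is
\[
\lessapprox K_0^C\max_{(\theta_i')}\int\min_i(u_i^*)^2d\mu\lessapprox R^{n/d-c_2+C\kappa}\le R^{n/d-c_2/2}\,,
\]
if $\kappa$ is small. All three gains depend only on $n$, and the theorem follows on taking $\e$ small.
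\end{proof}

\section{Results on manifolds and Damek-Ricci spaces}

\begin{proof}[Proof of Theorem \ref{main}]
We take $\e_n=c_*/2$. Center the coordinates at the given curved point. Choose a cube $U$ and $t_0\le1/2$ so small that $(\mathscr H_1)$ and $(\mathscr H_2)$ hold, and $\gamma_x(t)$ lies in the projection of $\U$, for $x\in\overline U$ and $|t|\le t_0$.

Let $f$ have large frequency $R$. Divide $[-t_0,t_0]$ into intervals $J$ of length $\asymp c/R$, with $c$ small. In each of them choose $t_J$ with
\[
\|\chi S_{t_J}f\|_2^2\lesssim R\int_J\|\chi S_tf\|_2^2\,dt\,.
\]
Fix $J$, and divide $U$ into cubes $q$ of side $\asymp1/R$. Let $(x_q,t_q)$ maximize $|S_tf(\gamma_x(t))|$ over $\overline q\times\overline J$. Let $\mu$ give mass $R^{-n}$ to each of the points
\[
z_q=\big(\gamma_{x_q}(t_q),\ R(t_q-t_J)\big)\in\U\,.
\]
By $(\mathscr H_1)$ and $(\mathscr H_2)$,
\[
|x_q-x_{q'}|\lesssim|\gamma_{x_q}(t_q)-\gamma_{x_{q'}}(t_{q'})|+|t_q-t_{q'}|^{1/2}\,.
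\]
The last term is always $O(R^{-1/2})$, which gives \eqref{M2}. If $|z_q-z_{q'}|\le2r$ with $r\ge1/R$, it is $O((r/R)^{1/2})=O(r)$, which gives \eqref{M1}. By \eqref{WKB}, \eqref{series} and Theorem \ref{weighted}, up to a negligible error,
\[
\int_U\sup_{t\in J}|S_tf(\gamma_x(t))|^2dx\lesssim R^{n/d-c_*}\|\chi S_{t_J}f\|_2^2\,.
\]
Summing over $J$ and using \eqref{LS}, we get for every $\e>0$
\[
\Big\|\sup_{|t|\le t_0}|S_tf(\gamma_x(t))|\Big\|_{L^2(U)}\lesssim R^{\frac n{2d}-\e_n+\e}\|f\|_2\,.
\]
For data with bounded spectrum, $S_tf(x)$ is continuous and locally $O(\|f\|_2)$, by elliptic regularity. So for $f\in H^\beta(M)$, the maximal functions of the Littlewood-Paley pieces are summable in $L^2(U)$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By the last proof, for almost every $x\in U$ the series defining $S_tf(\gamma_x(t))$ converges uniformly in $|t|\le t_0$. Its sum is therefore continuous in $t$, and for almost every $x$ it equals $f(x)$ at $t=0$. The lower bound for $\beta(M)$ is Theorem \ref{counter}. It remains to check that almost every point is curved, and that \eqref{LS} holds.

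\smallskip
\emph{Curved points.} Damek-Ricci spaces and symmetric spaces of noncompact type are Hadamard manifolds with negative definite Ricci tensor \cite{BTV,Hel}. So all their points are curved.

On an analytic manifold, the points which are not curved form either a null set or all of $M$. In case (4) the sectional curvatures at the origin equal a non-zero constant, so the origin is curved. In case (3), suppose that no point is curved. Let $N_j(x)\subset T_xM$ be the common kernel of the $\nabla^i\mathcal R$ with $i\le j$. Then $N_0\supset\dots\supset N_n\ne0$. So on some open set, two consecutive $N_j=N_{j+1}$ form a smooth subbundle.

Differentiating $(\nabla^i\mathcal R)\xi=0$, $i\le j$, for a section $\xi$ shows that this bundle is parallel. It is also flat, so it has a non-zero local parallel section. This section is a Killing field, so it extends to $M$ by \cite{N}, and the extension is parallel by analyticity. By de Rham's theorem $M$ splits off a line, a contradiction.

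\smallskip
\emph{Local smoothing.} In case (3) this is a hypothesis. In the other cases let $\psi=(1+r^2)^{1/2}$, where $r$ is the distance to a base point in (1) and (2), and $r=|x|$ in (4). We claim that $\Hess\psi$ is positive definite, and that $\nabla\psi$, $\Delta\psi$, $\nabla\Delta\psi$ and $\Delta^2\psi$ are bounded.

In case (4) this follows from the Euclidean computation, because the Christoffel symbols are $O(\sigma|x|e^{-|x|^2})$. On a Hadamard manifold $\Hess(r^2/2)\ge g$, so $\Hess\psi\ge\psi^{-3}g$. On a Damek-Ricci space, the radial part of $\Delta$ is \cite{ADY}
\[
\partial_r^2+\Big(\frac{m_{\mathfrak v}+m_{\mathfrak z}}2\coth\frac r2+\frac{m_{\mathfrak z}}2\tanh\frac r2\Big)\partial_r\,,
\]
where $m_{\mathfrak v}$ and $m_{\mathfrak z}$ are the dimensions of the two layers, and the bounds follow. On a symmetric space, the radial part is $\Delta_{\mathfrak a}+\sum_{\alpha>0}m_\alpha\coth\alpha\;\partial_\alpha$. Applying it once shows that $\Delta\psi$ is a Weyl-invariant function on $\mathfrak a$, bounded together with all its derivatives. Applying it again gives a bounded function, since $\partial_\alpha\Delta\psi$ vanishes on the wall $\alpha=0$. This proves the claim.

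Let $f$ have frequency $R$, and put $u=S_tf$. The Morawetz identity
\[
\frac d{dt}\operatorname{Im}\int\bar u\,\langle\nabla\psi,\nabla u\rangle=-2\int\Hess\psi(\nabla u,\nabla\bar u)+\frac12\int(\Delta^2\psi)|u|^2
\]
gives $\int_{-1}^1\|\chi\nabla u\|_2^2\,dt\lesssim R\|f\|_2^2$ for every real cut-off $\chi$. For $\tilde u=(-\Delta)^{-1}u$, the same bound holds with $R^{-3}$ in place of $R$. Integrating by parts in $\|\chi u\|_2^2=\langle\chi^2u,-\Delta\tilde u\rangle$, we find
\[
\|\chi u\|_2^2\lesssim\|\chi\nabla u\|_2\|\chi\nabla\tilde u\|_2+\big\||\nabla\chi|\,\nabla\tilde u\big\|_2^2\,.
\]
Integration in $t$ gives \eqref{LS}.
\end{proof}

\section{Concluding remarks}
The results above leave several questions open.
\begin{enumerate}
\item What is the exact value of $\beta(\mathbb H^n)$? Is the exponent the same for all Damek-Ricci spaces of a given dimension? Our bounds do not decide whether $\beta(\mathbb H^n)$ tends to $1/2$ as $n\to\infty$.

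\medskip

\item On a product $\R\times M'$, inequality \eqref{ricci} fails for the coordinate function of the line, and our method gives no gain. Is $\beta(\R\times M')<\frac n{2(n+1)}$ whenever $M'$ is a non-flat analytic Hadamard manifold with the local smoothing property?

\medskip

\item A quantitative proof of Lemma \ref{gain} is the main step needed for an explicit value of $\e_n$.
\end{enumerate}

\end{document}
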